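# Bounded primitives and Zimmer's conjecture for measure-preserving $C^1$ actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the measure-preserving case of Zimmer's conjecture for $C^1$ actions, with the conjectured dimension bounds. Below the first bound the action factors through a compact Lie group, and below both bounds it is finite. For $C^r$ actions with $r>1$ we obtain a continuous invariant Riemannian metric, and we show that this fails for $r=1$. We also prove that every measure-preserving $C^1$ action of a Kazhdan group on a closed surface is finite. The proof rests on a dichotomy, according to whether or not the volume of the bundle of inner products has a bounded primitive.

## 1. Introduction

Throughout, $M$ is a closed connected smooth manifold of dimension $d\ge1$. A *Kazhdan group* is a discrete group with property (T).

Let $G$ be a connected semisimple Lie group with finite centre, all of whose simple factors have real rank at least $2$. Let $n(G)$ be the least dimension of a nontrivial real representation of $\mathfrak g$. Let $d(G)$ be the least codimension of a proper subalgebra of the compact real form of $\mathfrak g_{\mathbb C}$. Zimmer conjectured that a volume-preserving action on $M$ of a lattice in $G$ is isometric if $d<n(G)$, and finite if also $d<d(G)$. The conjecture is stated for $C^1$ actions in [LM, Conjecture 1.1].

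### Previous results

- Polterovich [P] and Franks–Handel [FH] treated non-uniform lattices acting on surfaces.
- Brown, Fisher and Hurtado [BFH1, BFH2] proved the conjecture for $C^{1+\alpha}$ actions of lattices in groups such as $\mathrm{SL}(n,\mathbb R)$ and $\mathrm{Sp}(2n,\mathbb R)$. An, Brown and Zhang [ABZ] improved the bounds for many non-split groups.
- Lee and Miller [LM] recently proved it for all $G$ and all invariant probability measures, for $C^r$ actions with $r\ge 10\lfloor d/4\rfloor+9$. In that regularity they show that a Kazhdan group preserving a probability measure and a measurable metric preserves a $C^{r-1-\delta}$ metric. They deduce that measure-preserving $C^9$ actions of Kazhdan groups on surfaces are finite.
- For volume-preserving $C^1$ actions, the best result requires $d\le\operatorname{rank}_{\mathbb R}G$, with $G$ simple. It is due to Brown, Damjanović and Zhang [BDZ], together with [BFH2].

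### New results

**Theorem A.** *Let a lattice $\Gamma<G$ act on $M$ by $C^1$ diffeomorphisms preserving a Borel probability measure. Suppose $d<n(G)$.*

1. *The closure of the image of $\Gamma$ in $\mathrm{Homeo}(M)$ is a compact Lie group.*
2. *If also $d<d(G)$, the image is finite.*
3. *If the action is $C^r$ with $1<r\le\infty$, it preserves a Riemannian metric that is $C^{r'}$ for every $r'<r-1$.*

For lattices in $\mathrm{Sp}(2n,\mathbb R)$, this extends the known range of $C^1$ finiteness from $d\le n$ to the optimal range $d\le 2n-1$. For split $E_8$ it extends it from $d\le8$ to $d\le111$.

**Theorem B.** *Every $C^1$ action of a Kazhdan group on a closed surface that preserves a Borel probability measure has finite image.*

The hypothesis $r>1$ in Theorem A(3) cannot be removed.

**Theorem C.** *For $G=\mathrm{SO}(4,3)^0$, where $n(G)=7$, some lattice has a volume-preserving $C^1$ action on $S^6$ that preserves no continuous Riemannian metric.*

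Theorems A and C settle the measure-preserving conjecture in every regularity $r\ge1$. We make no claim about Zimmer's conjecture for actions without an invariant measure.

Theorems A and B follow from Theorem D in Section 2, which assumes no invariant measure. It gives a uniform gap for Lyapunov exponents that is new even for smooth actions. If a single stationary measure has exponents below a constant depending only on the random walk and on $d$, then the action has compact closure.

### Method

Part of the argument has a parallel in Kędra's paper [K]. He shows that a closed $2$-form has a bounded primitive on the universal cover exactly when it satisfies a linear isoperimetric inequality. He also shows that a bounded primitive of the volume form forces exponential growth and non-amenability [K, §§4, 6].

Here the universal cover corresponds to the bundle of inner products on $M$, and the deck group to the acting group. A bounded primitive then forces exponential growth of derivatives. If there is no bounded primitive, we obtain an invariant metric on a set of positive volume, and the isoperimetric inequality gives it exponential tails.

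The main new step is Proposition 7: slow growth of derivatives along the random walk, once begun, persists forever with high probability. Its proof uses only the uniform continuity of the derivative.

Several other ideas are borrowed. The Hahn–Banach argument in Lemma 1 goes back to Sullivan, Gromov and Block–Weinberger [BW]. Property (T) was used to produce absolutely continuous invariant measures in [KLZ]. The passage from $L^p$ bounds to Lie groups follows [BDZ], and the final smoothing follows [FM2, BFH1].

## 2. The dichotomy

Let $\Gamma$ be a Kazhdan group acting on $M$ by $C^1$ diffeomorphisms. Fix a finite symmetric generating set $S$ containing the identity. In a unitary or orthogonal representation, let $P$ be the average over $S$, and let $\Pi$ be the projection onto the invariant vectors. By property (T) there is $\kappa=\kappa(\Gamma,S)>0$ such that, in every such representation,

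$$\|P^n-\Pi\|\le e^{-\kappa n}.\tag{1}$$

Put $\kappa_1=1-e^{-\kappa}$. Let $s_1,s_2,\dots$ be independent and uniform in $S$, and put $\gamma_n=s_n\cdots s_1$. The symbols $\mathbb P$ and $\mathbb E$ refer to this random walk.

### The bundle of inner products

Fix a smooth metric $g$ whose volume measure $m$ has mass $1$. Let $Y_x$ be the space of inner products on $T_xM$. For $q,q'\in Y_x$ put $\rho(q,q')=(\sum_i\log^2 a_i)^{1/2}$, where the $a_i^2$ are the eigenvalues of $q'$ relative to $q$. Then $Y_x\cong \mathrm{GL}(d,\mathbb R)/\mathrm O(d)$ is a Hadamard manifold. Put

$$\ell(\gamma,x)=\rho\big((\gamma^*g)_x,g_x\big).$$

This function is continuous in $x$, and

$$\|D_x\gamma\|\le e^{\ell(\gamma,x)},\qquad \ell(\gamma\gamma',x)\le\ell(\gamma,\gamma'x)+\ell(\gamma',x).$$

Fix $L\ge1$ with $\ell\le L$ on $S\times M$. For a probability measure $\nu$ that is stationary for the walk, subadditivity gives a limit

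$$\chi(\nu)=\lim_n\frac1n\int\mathbb E\,\ell(\gamma_n,x)\,d\nu(x).$$

For ergodic $\nu$, this is the Euclidean norm of the vector of Lyapunov exponents.

On $Y=\bigsqcup_xY_x$ define $d\mathfrak m=J(q)\,dq\,dm(x)$. Here $dq$ is the Riemannian volume of $Y_x$, and $J(q)$ is the ratio of the volume elements of $q$ and $g_x$. The group acts on $Y$ by push-forward, isometrically on fibres, and $J(\gamma q)\operatorname{Jac}_x\gamma=J(q)$. So the infinite measure $\mathfrak m$ is $\Gamma$-invariant.

We say that $\mathfrak m$ **has a bounded primitive** if there are $f_s\in L^\infty(Y)$ with

$$\sum_{s\in S}(f_s-f_s\circ s^{-1})=1\quad\text{a.e.}$$

This is the analogue, on the orbit graphs, of a bounded primitive of the volume form.

**Theorem D.** *There is $c_d>0$, depending only on $d$, with the following property.*

**(H)** *If $\mathfrak m$ has a bounded primitive, then $\chi(\nu)\ge c_d\kappa$ for every stationary probability measure $\nu$.*

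**(C)** *If $\mathfrak m$ has no bounded primitive, then:*

1. *$\Gamma$ preserves a measurable Riemannian metric $h$, defined $m$-a.e., with $h,h^{-1}\in L^p(m)$ for all $p<\infty$;*
2. *the closure of the image of $\Gamma$ in $\mathrm{Homeo}(M)$ is a compact Lie group;*
3. *if the action is $C^r$ with $1<r\le\infty$, it preserves a Riemannian metric that is $C^{r'}$ for every $r'<r-1$.*

*In particular, conclusions 1–3 hold as soon as one stationary measure has $\chi(\nu)<c_d\kappa$.*

**Lemma 1.** *The following are equivalent.*

- (a) *$\mathfrak m$ has a bounded primitive.*
- (b) *For some $C$, the linear isoperimetric inequality $\|v\|_1\le C\sum_s\|v-v\circ s\|_1$ holds on $L^1(Y)$.*
- (c) *$L^2(Y)$ has no nonzero invariant vector.*

*Proof.* Under (a), we have $\int|v|=\sum_s\int f_s\,(|v|-|v|\circ s)$, which gives (b). Under (b), the functional $(v-v\circ s)_s\mapsto\int v$ is well defined and bounded on a subspace of $L^1(Y)^S$. A Hahn–Banach extension gives (a).

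Applying (b) to the square of an invariant vector gives (c). Under (c), apply (1) to $u=|v|^{1/2}$:

$$\kappa_1\|v\|_1\le\langle(1-P)u,u\rangle=\frac1{2|S|}\sum_s\|u-u\circ s\|_2^2\le\frac1{2|S|}\sum_s\|v-v\circ s\|_1.\qquad\square$$

## 3. Two estimates, and the proof of (H)

The letter $C$ denotes constants depending only on the action, $S$ and $g$, unless we indicate otherwise.

Let $Y(t)=\{q:\rho(q,g)\le t\}$. On this set $J\le e^{dt}$, and balls in $Y_x$ grow at most exponentially. So $\mathfrak m(Y(t))\le Ce^{2bt}$ for some $b=b(d)>0$. For a Borel set $A\subset M$, let $v_A$ be the indicator of the part of $Y(1)$ lying over $A$.

**Lemma 2.** *For all $A$, $n$ and $t\ge0$,*

$$\int_A\mathbb P\big(\ell(\gamma_n,y)\le t\big)\,dm(y)\le Ce^{bt}\big(e^{-\kappa n}+\|\Pi v_A\|_2\big).$$

*Proof.* If $\ell(\gamma_n,y)\le t$, then $\gamma_n$ maps the fibre of $Y(1)$ over $y$ into $Y(t+1)$. All these fibres have the same mass. So the left side is at most $C\langle v_A,P^n1_{Y(t+1)}\rangle\le Ce^{bt}\|P^nv_A\|_2$. Now apply (1). $\square$

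Given $\varepsilon>0$ and an integer $N\ge1$, put $a=\varepsilon N$ and cut the walk into blocks:

$$w_i=s_{iN}\cdots s_{(i-1)N+1},\qquad X_i(x)=\ell(w_i,\gamma_{(i-1)N}x),\qquad \Lambda_k(x)=\sum_{i=1}^kX_i(x).$$

Then $0\le X_i\le NL$ and $\ell(\gamma_{kN},x)\le\Lambda_k(x)$. Choose $\delta>0$ such that $|\ell(w,x)-\ell(w,y)|\le a$ whenever $w\in S^N$ and $\operatorname{dist}(x,y)\le\delta$.

**Lemma 3.** *For any sample path, if $\operatorname{dist}(x,y)\le\delta e^{-\Lambda_k(x)-ak}$, then $|X_i(y)-X_i(x)|\le a$ for $1\le i\le k$.*

*Proof.* On the $\delta$-ball about $\gamma_{(i-1)N}x$ we have $\|Dw_i\|\le e^{X_i(x)+a}$. Induction on $i\le k$ gives

$$\operatorname{dist}(\gamma_{iN}x,\gamma_{iN}y)\le e^{\Lambda_i(x)+ai}\operatorname{dist}(x,y)\le\delta.$$

The choice of $\delta$ gives the claim. $\square$

**Proof of (H).** Let $\varepsilon>\chi(\nu)$. Choose $N$ with $\int\mathbb E\,\ell(\gamma_N,\cdot)\,d\nu\le a$. By stationarity, $\int\mathbb E\Lambda_k\,d\nu\le ak$. So for each $k$ some point $x$ satisfies $\mathbb P(\Lambda_k(x)\le2ak)\ge\frac12$.

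On this event, Lemma 3 gives $\ell(\gamma_{kN},\cdot)\le3ak$ on $B=B(x,\delta e^{-3ak})$. By Lemma 1, $\Pi=0$ on $L^2(Y)$. So Lemma 2 gives

$$\tfrac12m(B)\le Ce^{(3b\varepsilon-\kappa)Nk}.$$

For large $k$, $m(B)$ is comparable to $\delta^de^{-3d\varepsilon Nk}$. Letting $k\to\infty$ gives $\kappa\le3(b+d)\varepsilon$. So (H) holds with $c_d=1/(3(b+d))$. $\square$

In Sections 4–7 we assume that $\mathfrak m$ has no bounded primitive.

## 4. An invariant metric with exponential tails

By Lemma 1, the space of invariant vectors in $L^2(Y)$ is nonzero. Let $(v_i)$ be an orthonormal basis of it. The measure $\sum_i2^{-i}|v_i|^2\mathfrak m$ is finite and invariant. It projects to a nonzero finite invariant measure $\mu_0\ll m$.

Let $\Omega$ be an invariant Borel set equal to $\{d\mu_0/dm>0\}$ up to a null set. Every invariant vector of $L^2(Y)$ vanishes a.e. over $M\setminus\Omega$.

Write $\bar f$ for the conditional expectation of $f$ with respect to $\mu_0$ and the invariant sets. Its values are the integrals of $f$ over the ergodic components. It does not change when $\mu_0$ is replaced by an equivalent finite invariant measure.

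For an invariant measurable metric $h$ on $\Omega$, the function $\phi=\rho(h,g)$ satisfies $\phi(\gamma x)=\rho(h_x,(\gamma^*g)_x)$. Hence

$$|\phi(\gamma x)-\phi(x)|\le\ell(\gamma,x)\le\phi(x)+\phi(\gamma x).\tag{2}$$

**Lemma 4.** *Let $\nu$ be an ergodic invariant probability measure. Suppose that $|f\circ s-f|\le L$ a.e. for all $s\in S$, and that $\nu(f>t)\le\frac12$. Then $\nu(f>t+jL)\le(1+\kappa_1/2)^{-j}$ for all integers $j\ge0$.*

*Proof.* If $\nu(A)\le\frac12$, then (1) gives the isoperimetric inequality

$$\nu(SA\setminus A)\ge\langle(1-P)1_A,1_A\rangle\ge\tfrac12\kappa_1\nu(A).$$

Apply it to $A=\{f>u+L\}$ with $u\ge t$, noting that $A\subset SA\subset\{f>u\}$. $\square$

**Proposition 5.** *There are an invariant measurable metric $h$ on $\Omega$ and a constant $c>0$ such that $\phi=\rho(h,g)$ satisfies, almost everywhere,*

$$\bar\phi\le L/\kappa_1,\qquad \overline{1_{\{\phi\ge u\}}}\le Ce^{-cu}\quad(u\ge0).\tag{3}$$

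*Proof.* Disintegrating $\sum_i2^{-i}|v_i|^2\mathfrak m$ gives an equivariant family of probability measures $\theta_x$ on $Y_x$. Take the least integer $r$ for which some open $r$-ball has $\theta_x$-mass greater than $\frac12$. The centres of such balls form a nonempty open set of diameter at most $2r$. Its circumcentre $h_0(x)$ defines an invariant measurable metric.

By (2) and Lemma 4, $\rho(h_0,g)$ is square integrable on almost every ergodic component. After multiplying $\mu_0$ by a bounded positive invariant function, we may assume $\rho(h_0,g)\in L^2(\mu_0)$.

The sections of $Y$ at finite $L^2(\mu_0)$-distance from $g$ form a complete CAT(0) space. The invariant sections form a nonempty closed convex subset. Let $h$ be its point nearest to $g$, and put $\xi(x)=\exp_{h_x}^{-1}(g_x)$, so that $|\xi|=\phi$.

The group acts orthogonally on the $L^2$ sections of the bundle with fibres $T_{h_x}Y_x$. If $\eta$ is an invariant section, then $\exp_h(t\eta)$ is an invariant metric for every $t$. The first variation formula therefore gives $\langle\xi,\eta\rangle=0$. For an invariant set $E$, the section $1_E\eta$ is also invariant, so $\Pi(1_E\xi)=0$.

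Inverse exponential maps of Hadamard manifolds are $1$-Lipschitz. Hence $|s^*\xi-\xi|\le\rho(s^*g,g)\le L$ pointwise. By (1),

$$\kappa_1\|1_E\xi\|_2\le\|(1-P)(1_E\xi)\|_2\le L\,\mu_0(E)^{1/2}.$$

Since $E$ is an arbitrary invariant set, $\overline{\phi^2}\le(L/\kappa_1)^2$. This gives the first bound in (3). The second follows from Lemma 4 with $t=2L/\kappa_1$. $\square$

Fix this $h$, and put $\phi=\infty$ outside $\Omega$. Fix $R$ with $\overline{1_{\{\phi>R\}}}\le\frac14$. Let $\mu$ be the volume measure of $h$ on $\Omega$. It is invariant, and

$$e^{-d\phi}\le d\mu/dm\le e^{d\phi}\quad\text{on }\Omega.\tag{4}$$

The density $d\mu/d\mu_0$ is invariant, so $\frac34\mu(\Omega)\le\mu(\phi\le R)\le e^{dR}$. Thus $\mu$ is finite.

Let $v\in L^2(Y)$ be an invariant unit vector. Then $|v|^2\mathfrak m$ projects to an invariant probability measure absolutely continuous with respect to $\mu$. By (3), this measure gives $A=\{\phi\ge u\}$ mass at most $Ce^{-cu}$. Cauchy–Schwarz gives $|\langle v,v_A\rangle|\le Ce^{-cu/2}$, and hence $\|\Pi v_A\|_2\le Ce^{-cu/2}$. By Lemma 2, for $0\le u\le\infty$,

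$$\int_{\{\phi\ge u\}}\mathbb P\big(\ell(\gamma_n,y)\le t\big)\,dm(y)\le Ce^{bt}\big(e^{-\kappa n}+e^{-cu/2}\big).\tag{5}$$

**Lemma 6.** *There is $\tau\in(0,\kappa)$ with the following property. Let $\psi:M\to[0,1]$ be Borel, with $\bar\psi\le\beta$ almost everywhere on $\Omega$. Then for every Borel set $B\subset M$, every $n$ and every $t\ge0$,*

$$\int_B\mathbb E\big[1_{\{\ell(\gamma_n,y)\le t\}}\psi(\gamma_ny)\big]\,dm(y)\le\beta\,m(B)+Ce^{bt-\tau n}.$$

*Proof.* Put $u=\kappa n/(2d)$ and $\tau=\min(\kappa/2,\,c\kappa/(4d))$. The contribution of $\{\phi\ge u\}$ is at most $Ce^{bt-\tau n}$ by (5).

Let $f=1_{B\cap\{\phi<u\}}\,dm/d\mu$. By (4), $f\le e^{\kappa n/2}$. By (1) in $L^2(\mu)$, the remaining contribution is at most

$$\int f\,P^n\psi\,d\mu\le\int f\bar\psi\,d\mu+e^{-\kappa n}\|f\|_2\|\psi\|_2\le\beta\,m(B)+Ce^{-\kappa n/2}.\qquad\square$$

## 5. Slow growth persists

Suppose that derivatives at $x$ have grown slowly up to time $n$. Then a ball about $x$ of radius $e^{-O(\varepsilon n)}$ follows $x$ for a further time proportional to $n$. By Lemma 6, this ball has already equidistributed at time $n$. So the next stretch of the orbit of $x$ behaves like a $\mu$-typical one, and is again slow. The argument closes because the rate $\tau$ does not depend on $\varepsilon$.

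**Proposition 7.** *Let $0<\varepsilon<\min\{1,\tau/(6(b+d))\}$. There are integers $N,k_0$, an open set $V\subset M$ and a compact set $Z\subset V$ such that $\Gamma Z$ has full $\mu$-measure and*

$$\mathbb P\big(\ell(\gamma_{kN},x)\le6\varepsilon kN\big)\ge\tfrac12\qquad\text{for every }x\in V\text{ and every }k\ge k_0.\tag{6}$$

*Proof.* Choose $N$ with $a=\varepsilon N\ge2L/\kappa_1$, and use the notation of Section 3. Constants $C_\varepsilon$ may also depend on $\varepsilon$, $N$ and $\delta$.

*Step 1: typical points are slow.* Put $\psi_j(y)=\mathbb P(\Lambda_j(y)>2aj)$. We claim that

$$\overline{\psi_j}\le C_\varepsilon/j\quad\text{a.e.}\tag{7}$$

Let $y$ be distributed according to a typical ergodic component $\nu$ of $\mu$, independently of the walk. Each $\gamma_ny$ has law $\nu$. By (2) and (3), each $X_i(y)$ has mean at most $2L/\kappa_1\le a$.

Put $F=\mathbb E\,\ell(w_1,\cdot)$. For $i'>i$, the conditional expectation of $X_{i'}(y)$ given $y,w_1,\dots,w_i$ is $(P^{N(i'-i-1)}F)(\gamma_{iN}y)$. By (1) in $L^2(\nu)$,

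$$|\operatorname{Cov}(X_i,X_{i'})|\le(NL)^2e^{-\kappa N(i'-i-1)}.$$

Thus $\operatorname{Var}\Lambda_j\le C_\varepsilon j$, uniformly in $\nu$. Chebyshev's inequality gives (7).

*Step 2: a slow point is unlikely to stop being slow.* Let $k\ge2L/\varepsilon$ and $j=\lfloor\varepsilon k/L\rfloor$, so that $\varepsilon k/(2L)\le j\le k$. We claim that for **every** $x\in M$,

$$\mathbb P\big(\Lambda_k(x)\le3ak\ \text{ and }\ \Lambda_{k+j}(x)>3a(k+j)\big)\le C_\varepsilon/k.\tag{8}$$

Call this event $E$. On $E$ we have $\Lambda_{k+j}(x)\le3ak+NLj\le4ak$, and so $\Lambda_{k+j}(x)+a(k+j)\le6ak$. Lemma 3 therefore applies, up to block $k+j$, to every $y$ in the non-random ball $B=B(x,\delta e^{-6ak})$. On $E$ it gives

$$\ell(\gamma_{kN},y)\le4ak,\qquad\sum_{i=k+1}^{k+j}X_i(y)>3aj-aj=2aj.$$

The blocks after the $k$-th are independent of the first $k$. Hence, for each $y\in B$,

$$\mathbb P(E)\le\mathbb E\big[1_{\{\ell(\gamma_{kN},y)\le4ak\}}\,\psi_j(\gamma_{kN}y)\big].$$

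Average over $B$, and use Lemma 6 and (7):

$$\mathbb P(E)\le\frac{C_\varepsilon}{j}+\frac{Ce^{4abk-\tau Nk}}{m(B)}\le\frac{C_\varepsilon}{j}+C_\varepsilon e^{((4b+6d)\varepsilon-\tau)Nk}.$$

The exponent is negative by the choice of $\varepsilon$. This proves (8).

*Step 3: iteration.* Given $k_0\ge2L/\varepsilon$, put $k_{i+1}=k_i+\lfloor\varepsilon k_i/L\rfloor$. Then $(1+\varepsilon/(2L))k_i\le k_{i+1}\le2k_i$. Choose $k_0$ so large that the bounds (8) at the times $k_i$ sum to at most $\frac16$, and that $\overline{\psi_{k_0}}\le\frac18$. Define

$$V=\{x:\mathbb P(\Lambda_{k_0}(x)<3ak_0)>\tfrac23\},\qquad Z=\{x:\psi_{k_0}(x)\le\tfrac14\}.$$

For each of the finitely many relevant sample paths, $\Lambda_{k_0}$ is continuous. So $V$ is open and $Z$ is closed. Clearly $Z\subset V$. Also $\overline{1_{M\setminus Z}}\le4\overline{\psi_{k_0}}\le\frac12$, so the invariant set $M\setminus\Gamma Z$ is $\mu$-null.

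Let $x\in V$. By (8), with probability at least $\frac23-\frac16=\frac12$ we have $\Lambda_{k_i}(x)\le3ak_i$ for all $i$. Since $\Lambda_k$ is nondecreasing and $k_{i+1}\le2k_i$, this implies $\Lambda_k(x)\le6ak$ for all $k\ge k_0$. $\square$

## 6. Proof of (C)(1) and (C)(2)

Fix $p>d$. Apply Proposition 7 with $\varepsilon$ so small that also $3\varepsilon(2p+d)<\kappa$.

**The metric is defined almost everywhere on $V$.** Let $n=kN$ with $k\ge k_0$. By (6), and by (5) with $u=\infty$,

$$\tfrac12m(V\setminus\Omega)\le Ce^{(6b\varepsilon-\kappa)n}.$$

The right side tends to $0$. So $m(V\setminus\Omega)=0$, and $V\subset\operatorname{supp}\mu$.

**Integrability on $V$.** Let $A=V\cap\{\phi>R+6\varepsilon n\}$. By (2) and (6), for $\mu$-a.e. $x\in A$ we have $\phi(\gamma_nx)>R$ with probability at least $\frac12$. By (1) and the choice of $R$,

$$\tfrac12\mu(A)\le\int_AP^n1_{\{\phi>R\}}\,d\mu\le\tfrac14\mu(A)+e^{-\kappa n}\mu(M)^{1/2}\mu(A)^{1/2}.$$

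Thus $\mu(A)\le Ce^{-2\kappa n}$. Since $6\varepsilon(2p+d)<2\kappa$, summing over $k$ gives

$$I:=\int_Ve^{(2p+d)\phi}\,d\mu<\infty.$$

Now use (2), (4), Hölder's inequality and the invariance of $\mu$. For every $\gamma\in\Gamma$,

$$\int_{V\cap\gamma^{-1}V}\|D\gamma\|^p\,dm\le\int_{V\cap\gamma^{-1}V}e^{(p+d)\phi}\,e^{p\,\phi\circ\gamma}\,d\mu\le I.\tag{9}$$

**Finitely many translates of $V$ cover $M$.** Choose a smooth function $f:M\to[0,1]$ that equals $1$ near $Z$ and has compact support $Z'\subset V$. By (9), the gradients of the functions $f\circ\gamma$ are bounded in $L^p(V,m)$, uniformly in $\gamma$. Since $p>d$, Morrey's inequality gives $\delta_1>0$ such that, for all $z\in Z$ and $\gamma\in\Gamma$:

- $f=1$ on $B_z:=B(z,\delta_1)$;
- the oscillation of $f\circ\gamma$ on $B_z$ is less than $1$.

If $\gamma B_z$ meets $B_{z'}$, then $f\circ\gamma$ takes the value $1$ on $B_z$, and so $f(\gamma z)>0$. Thus

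$$z,z'\in Z,\quad\gamma B_z\cap B_{z'}\ne\emptyset\quad\Longrightarrow\quad\gamma z\in Z'.\tag{10}$$

Since $Z$ is a compact subset of $\operatorname{supp}\mu$, we have $\inf_{z\in Z}\mu(B_z)>0$. As $\mu$ is finite and invariant, there is a finite maximal disjoint family $\sigma_iB_{z_i}$, with $\sigma_i\in\Gamma$ and $z_i\in Z$. Every set $\gamma B_z$ meets a member of this family. So (10) gives $\Gamma Z\subset\bigcup_i\sigma_iZ'$. This union is closed and has full $\mu$-measure. Hence

$$\operatorname{supp}\mu\subset\bigcup_i\sigma_iZ'\subset\bigcup_i\sigma_iV\subset\operatorname{supp}\mu.$$

So $\operatorname{supp}\mu$ is nonempty, open and closed. Since $M$ is connected, $M=\bigcup_i\sigma_iV$.

**Conclusion.** It follows that $m(\Omega)=1$. By (2), it also follows that $\int_Me^{(2p+d)\phi}\,d\mu<\infty$. Neither $h$ nor $\mu$ depends on $p$. So (4) gives $e^\phi\in L^p(m)$ for all $p<\infty$, which is (C)(1).

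The computation (9) now applies on all of $M$:

$$\sup_{\gamma\in\Gamma}\|D\gamma\|_{L^p(m)}<\infty\qquad\text{for every }p<\infty.\tag{11}$$

By Morrey's inequality, the elements of $\Gamma$ are uniformly Hölder with any given exponent less than $1$. The same holds for their inverses. By Arzelà–Ascoli, their closure $K\subset\mathrm{Homeo}(M)$ is a compact group, and its elements satisfy the same Hölder bounds.

The Hölder case of the Hilbert–Smith conjecture, due to Maleshich [Mal] (see also [BDZ, §3]), states that a compact group acting faithfully on $M$ by Hölder homeomorphisms of exponent greater than $d/(d+1)$ is a Lie group. This proves (C)(2). $\square$

## 7. Proof of (C)(3)

It suffices to treat finite $r>1$, because the metric constructed below does not depend on $r$. Constants may now depend on the exponents involved.

Embed $M$ in a Euclidean space, and write $\|f\|_r$ for $1$ plus the $C^r$ norm of $f$. We use the standard composition inequality [H, Appendix A]

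$$\|f_1\circ f_2\|_r\le C\big(\|f_1\|_r\|f_2\|_1^r+\|f_1\|_1\|f_2\|_r\big).$$

Put $\alpha_n=\max_{\gamma\in S^n}\|\gamma\|_r$ and $\beta_n=\max_{\gamma\in S^n}\|\gamma\|_1$. These sequences are nondecreasing, and

$$\alpha_{2n}\le C\alpha_n\beta_n^r.\tag{12}$$

Since $\beta_n\le Ce^{Ln}$, iterating (12) along powers of two gives $\log\alpha_n=O(n)$.

Fix $0<\sigma<\min(1,r-1)$, and apply the interpolation inequality

$$\|u\|_{C^0}\le C\|u\|_{L^p}^{1-\theta}\|u\|_{C^\sigma}^{\theta},\qquad\theta=\frac d{d+\sigma p},$$

to $u=D\gamma$. By (11) we may take $p$ arbitrarily large, so $\log\beta_n=o(n)$. Then (12) gives $\log\alpha_n=o(n)$. Consequently $\gamma^*g$ and its dual metric have $C^{r-1}$ norms at most $e^{o(n)}$, uniformly for $\gamma\in S^n$.

Put $g_n=\mathbb E\,\gamma_n^*g$. The group acts orthogonally on symmetric $2$-tensors with the norm $(\int|T|_h^2\,d\mu)^{1/2}$. By (C)(1), $g$ has finite norm, and this norm dominates a multiple of the $L^1(m)$ norm defined by $g$. So (1) and the preceding paragraph give

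$$\|g_{n+1}-g_n\|_{L^1}\le Ce^{-\kappa n},\qquad\|g_{n+1}-g_n\|_{C^{r-1}}\le e^{o(n)}.$$

By interpolation, $g_n$ converges in $C^{r'}$ for every $r'<r-1$. The limit $g_\infty=\Pi g$ is invariant.

The same argument shows that the averages $g_n'$ of the dual metrics converge uniformly. For a vector $v$ and a covector $\lambda$ at the same point, Cauchy–Schwarz gives $\lambda(v)^2\le g_n(v,v)\,g_n'(\lambda,\lambda)$. So $g_\infty$ is positive definite everywhere. This completes the proof of Theorem D. $\square$

## 8. Proofs of Theorems A and B

We use the following published results. In the first two, $\Gamma$ is a lattice in $G$, and so has property (T).

- **Cocycle superrigidity** (Zimmer; Fisher–Margulis [FM1, Theorem 1.4]). Consider a measurable $\mathrm{GL}(d,\mathbb R)$-cocycle over an ergodic probability-preserving action of $\Gamma$, bounded for each group element. If $d<n(G)$, it is cohomologous to an $\mathrm O(d)$-valued cocycle.
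- **Superrigidity with compact target** (Margulis [Mar]; see [BFH1, §2.3]). If $\Gamma$ maps densely into a compact connected semisimple Lie group, then each simple factor of that group's Lie algebra is a compact form of a simple factor of $\mathfrak g_{\mathbb C}$.
- **Kernels of negative type** [BHV, Chapter 2]. The distance on the real hyperbolic plane is conditionally of negative type. On a Kazhdan group, every function conditionally of negative type is bounded.
- **Subgroups of $\mathrm{SO}(3)$** (Zimmer [Z]). Every homomorphism from a Kazhdan group to $\mathrm{SO}(3)$ has finite image.

Both proofs use one observation. Suppose that (C) holds and that the image of $\Gamma$ is infinite. Then the identity component $K^0$ of its closure is nontrivial, and a finite-index subgroup of $\Gamma$ maps densely into $K^0$. That subgroup has finite abelianization, so $K^0$ is semisimple. Any almost simple factor $K_1$ of $K^0$ acts nontrivially on $M$. It therefore has an orbit $K_1/H$, topologically embedded in $M$, with

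$$0<\dim K_1/H\le d.\tag{13}$$

**Proof of Theorem A.** Let $\nu$ be an ergodic invariant probability measure. By cocycle superrigidity, there is a measurable invariant metric defined $\nu$-a.e. Inequality (2) holds for this metric, so $\ell(\gamma_n,x)/n\to0$ in probability with respect to $\nu\otimes\mathbb P$. These functions are bounded by $L$, so $\chi(\nu)=0$.

Theorem D now gives assertions 1 and 3. If the image is infinite, then (13) and superrigidity with compact target give $d\ge d(G)$. This proves assertion 2. $\square$

**Proof of Theorem B.** For $d=2$, the space $Y_x$ is the product of a rescaled hyperbolic plane and a line. Let $\rho_1\ge\rho$ be the sum of the distances in the two factors. It is invariant under linear isomorphisms and is conditionally of negative type.

If $\nu$ is an invariant probability measure, then $\gamma\mapsto\int\rho_1(\gamma^*g,g)\,d\nu$ is conditionally of negative type on $\Gamma$, hence bounded. So $\chi(\nu)=0$, and (C) holds.

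Suppose that the image is infinite. By (13), $K_1$ acts with finite kernel on a homogeneous space of dimension at most $2$, preserving a Riemannian metric there. So $\dim K_1\le3$, and $K^0$ surjects onto $\mathrm{SO}(3)$. A finite-index subgroup of $\Gamma$ then has dense image in $\mathrm{SO}(3)$, which is impossible. $\square$

## 9. Proof of Theorem C

Let $Q=x_1^2+\dots+x_4^2-\sqrt2\,(x_5^2+x_6^2+x_7^2)$. Then $\Gamma=\mathrm{SO}(Q,\mathbb Z[\sqrt2])\cap\mathrm{SO}(Q,\mathbb R)^0$ is a lattice in $G$. Galois conjugation embeds it in $\mathrm{SO}(7)$, so it acts faithfully by isometries on $S^6$.

Let $\mathcal X$ be the closure of the set of smooth volume-preserving conjugates of this action, in the Polish space of volume-preserving $C^1$ actions. For each $T$, the set

$$\mathcal U_T=\{\alpha\in\mathcal X:\|D\alpha(\gamma)\|_\infty>T\text{ for some }\gamma\}$$

is open. We show that it is dense. Baire's theorem then gives an action with unbounded derivatives, and such an action preserves no continuous metric.

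Let $\alpha$ be one of the smooth conjugates. Its image lies in the compact isometry group of a smooth metric $g'$. The fixed set of each nontrivial element has measure zero, so we may choose a point $x$ with trivial stabilizer. Given $n$, choose a ball $B$ about $x$ whose translates $\alpha(\gamma)B$, for word length $|\gamma|\le n+1$, are pairwise disjoint.

Choose a smooth divergence-free vector field, compactly supported in $B$, that vanishes at $x$ and whose derivative at $x$ has eigenvalue $1$. Take it of the form $\lambda\zeta(\cdot/\lambda)$, for a fixed field $\zeta$ in a fixed volume-preserving chart and small $\lambda$. Then its $C^1$ norm is bounded independently of $n$. Let $\Phi^t$ be its flow, and put

$$t(\gamma)=\max(0,n-|\gamma|)/\sqrt n.$$

Define a smooth volume-preserving diffeomorphism $F$ to be $\alpha(\gamma)\Phi^{t(\gamma)}\alpha(\gamma)^{-1}$ on $\alpha(\gamma)B$ for $|\gamma|\le n+1$, and the identity elsewhere. Put $\alpha'=F^{-1}\alpha F$. For $s\in S$,

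$$\alpha(s)^{-1}\alpha'(s)=\alpha(\gamma)\,\Phi^{t(\gamma)-t(s\gamma)}\,\alpha(\gamma)^{-1}\quad\text{on }\alpha(\gamma)B,\ |\gamma|\le n,$$

and this map is the identity elsewhere. Since $|t(\gamma)-t(s\gamma)|\le n^{-1/2}$, the actions $\alpha'$ converge to $\alpha$ in $C^1$ as $n\to\infty$.

On the other hand, for $|\gamma|=n$ we have $\alpha'(\gamma)=\alpha(\gamma)\Phi^{\sqrt n}$ on $B$. Its derivative at $x$ has $g'$-norm at least $e^{\sqrt n}$. So $\alpha'\in\mathcal U_T$ for large $n$, and $\mathcal U_T$ is dense. $\square$
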